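# The regularity problem for axisymmetric viscous flows in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth axisymmetric solutions of the incompressible Navier–Stokes equations in $\mathbb R^d$, $d\ge4$, exist for all time, for data and forces of any size. The same holds for swirl-free flows invariant under any compact connected group of rotations whose generic orbits have codimension two. The maximum principle behind the three-dimensional theorem of Ladyzhenskaya and Ukhovskii–Yudovich fails when $d\ge4$. We replace it by a Nash estimate from which the transport drops out, together with a lower bound for the circulation absorbed at the axis. We also obtain a scale-invariant bound for the velocity that depends only on the initial circulation.

## 1 Introduction

### 1.1 The regularity problem

The regularity problem asks whether smooth solutions of the Navier–Stokes equations

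$$
\partial_tu+u\cdot\nabla u+\nabla p=\Delta u+f,\qquad \operatorname{div}u=0,\qquad u(0)=u_0,\tag{1.1}
$$

in $\mathbb R^d$ remain smooth. A classical test case is that of axisymmetric flows without swirl,

$$
u=u_r(t,r,z)\frac{x'}{r}+u_z(t,r,z)e_d,\qquad x=(x',z),\quad r=|x'| .
$$

When $d\ge4$, every vector field that commutes with the rotations about the $z$-axis has this form. Set $k=d-2$ and $\omega=\partial_ru_z-\partial_zu_r$. If $f=0$, the relative vorticity $\xi=\omega/r^k$ satisfies

$$
\partial_t\xi+u\cdot\nabla\xi=\xi_{rr}+\frac{3k}{r}\xi_r+\xi_{zz}+\frac{2k(k-1)}{r^2}\,\xi .\tag{1.2}
$$

For $d=3$ the last term vanishes and $\xi$ obeys the maximum principle. This is the basis of the global regularity theorem of Ladyzhenskaya [14] and Ukhovskii and Yudovich [23]. Scale-invariant estimates in three dimensions were later found by Feng and Šverák [8] and by Gallay and Šverák [9], again starting from the equation for $\xi$.

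For $d\ge4$ the last term in (1.2) is singular and has the unfavorable sign. The function $\xi$ is in general not even bounded, since a smooth $\omega$ vanishes only to first order on the axis. The energy is supercritical. The total circulation $\int|\omega|\,dr\,dz$ does not increase, but it is scale-invariant, and the general theory [11] turns such a bound into regularity only when it is small.

Whether smooth axisymmetric flows can blow up in dimensions $d\ge4$ was asked for the Euler equations by Drivas and Elgindi [7]. Inviscid regularity was proved for a class of data in $d=4$ by Choi, Jeong and Lim [5] and by Miller and Tsai [17], and for $d\le6$ by Shao, Wei and Zhang [21]. These arguments use the exact transport of $\xi$, which viscosity destroys. For viscous flows in high dimensions, large smooth solutions have been constructed in the stationary case, for $d\le15$ by Li and Yang [16] and recently for all $d$ by Wang and Yang [24], and in the forward self-similar case by Lai, Zhang and Zheng [15]. To our knowledge, the Cauchy problem for large axisymmetric data has been open in every dimension $d\ge4$. We settle it here.

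### 1.2 The main results

Let $d\ge3$, and let $G\subset SO(d)$ be a compact connected group whose generic orbits have codimension two. We call a vector field $v$ *symmetric* if $v(gx)=gv(x)$ for all $g\in G$, and $v(x)$ is orthogonal to the orbit through $x$.

The group $SO(d-1)$ gives the flows above. The group $SO(a)\times SO(d-a)$, with $2\le a\le d-2$, gives bi-rotational flows, whose inviscid dynamics in $\mathbb R^4$ was considered in [12]. Another example is $SO(3)$ acting by conjugation on the five-dimensional space of traceless symmetric matrices. We write $H^\infty=\bigcap_sH^s$.

**Theorem 1.1.** *Let $u_0\in H^\infty(\mathbb R^d)$ be symmetric and divergence-free, and let $f\in C^\infty([0,\infty);H^\infty(\mathbb R^d))$ be symmetric. Then (1.1) has a unique solution $u\in C^\infty([0,\infty);H^\infty(\mathbb R^d))$, and this solution is symmetric. In particular, if $d\ge4$, every $H^\infty$ solution with axisymmetric data and force is global.*

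The orbits of $G$ are parametrized by a planar sector $Q$, which is the half-plane $\{r>0\}$ in the axisymmetric case. A symmetric flow is described by a planar field on $Q$, and its vorticity by a scalar $\omega$. Norms $\|\cdot\|_p$ always refer to the planar Lebesgue measure on $Q$. The next theorem controls the solution by the circulation alone. It applies, in particular, to all symmetric Schwartz data.

**Theorem 1.2.** *In Theorem 1.1, assume that $f=0$ and $\omega(0)\in L^1(Q)$, and set $\Gamma=\max\{1,\|\omega(0)\|_1\}$. There is a constant $C$, depending only on $G$, such that*

$$
t^{1/2}\|u(t)\|_\infty+t^{3/4}\|\omega(t)\|_4\le\exp\exp(C\Gamma^4)\qquad\text{for all }t>0.
$$

*Moreover, $\|\omega(t)\|_1+t^{1/2}\|u(t)\|_\infty\to0$ as $t\to+\infty$.*

For $d=3$, bounds and decay of this kind are due to Gallay and Šverák [9].

Both theorems follow from an estimate for a linear equation. Let $m(y)$ be the volume of the orbit through $y\in Q$, and put $b=\nabla\log m$. The vorticity solves

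$$
\partial_t\omega+\nabla\cdot(u\omega)=\nabla\cdot(\nabla\omega+b\omega)+h,\quad \nabla\cdot(mu)=0\ \text{ in }Q,\qquad\omega=0\ \text{ on }\partial Q,\tag{1.3}
$$

with $h=\operatorname{curl}f$. We now regard $u$ and $h$ as given. A solution of (1.3) on $[0,T]$ is called *regular* if

$$
u\in C([0,T];H^\infty(\mathbb R^2)),\quad \omega\in C^1([0,T];H^\infty(\mathbb R^2)),\quad \omega(0)\in L^1(Q),\quad h\in L^1((0,T)\times Q).
$$

**Lemma 1.3.** *Let $\omega$ be a regular solution of (1.3) on $[0,T]$. Let $L>0$, $C_0\ge1$ and*

$$
\Gamma\ge\max\Big\{1,\ \|\omega(0)\|_1+\int_0^T\|h\|_1\,dt\Big\},\tag{1.4}
$$

*and define the length $\lambda(t)\in(0,L]$ by*

$$
\lambda(t)^{-6}=\Gamma^{-4}\|\omega(t)\|_4^4+L^{-6}.\tag{1.5}
$$

*Assume that on $[0,T]$*

$$
\|u\|_\infty\le C_0\Gamma\lambda^{-1},\qquad\|h\|_4\le\Gamma\lambda^{-3/2}L^{-2}.\tag{1.6}
$$

*Then, with a constant $C$ that depends only on $G$ and $C_0$,*

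$$
\lambda(t)^{-2}\le\frac{\exp\exp(C\Gamma^4)}{\min\{t,L^2\}}\qquad\text{for }0<t\le T.\tag{1.7}
$$

The first condition in (1.6) is what the Biot–Savart law provides. It is critical for the scaling and involves no smallness.

The starting point of the proof is the idea behind the flow-independent $L^p$–$L^\infty$ estimate of Berestycki, Kiselev, Novikov and Ryzhik [2, Lemma 1.3]. An incompressible flow preserves the $L^1$ bound and disappears from the energy identity, so Nash's inequality gives a smoothing rate that does not depend on the flow. That argument builds on [6, 19], and related ones have been applied to the vorticity in dimensions two and three [4, 8].

In (1.3) the $L^1$ bound holds for the measure $dy$, while the flow preserves $m\,dy$. This mismatch is the vortex stretching. We show that stretching can overcome the Nash term only when circulation is present within a distance of order $\Gamma\lambda$ from $\partial Q$. A barrier argument then shows that such circulation is absorbed at a rate comparable to $\lambda^{-2}$. Since the total circulation is finite, the vorticity can concentrate through only a bounded number of scales. Paying for each scale out of a finite monotone quantity is a familiar strategy for critical wave equations [22].

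Several questions remain. We do not know the true dependence on $\Gamma$ in Theorem 1.2, and the double exponential gives no information on the inviscid limit. The proof does not apply to flows with swirl or to no-slip walls, because circulation is then produced by the flow itself.

## 2 Reduction to a planar problem

### 2.1 The space of orbits

We use the following classical description of the action of $G$; see [10, 18] and [20, Chapters 5 and 6].

(i) There is a plane $\Sigma$ through the origin that meets every orbit, and is orthogonal to it at each point of intersection. We identify $\Sigma$ with $\mathbb R^2$.

(ii) There are $N\in\{1,2,3,4,6\}$ lines that cut $\Sigma$ into $2N$ equal sectors, and the reflection in each line is the restriction of an element of $G$. Fix one open sector $Q$. Every orbit meets $\bar Q$ exactly once, and $\operatorname{dist}(y,Gy')=|y-y'|$ for $y,y'\in\bar Q$. The points of $Q$ are principal: their orbits have tangent space $\Sigma^\perp$ there, and their isotropy group fixes $\Sigma$ pointwise.

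(iii) Let $\ell_j(y)=n_j\cdot y$, with $|n_j|=1$, be the distances from $y\in Q$ to these lines. The volume of the orbit is $m=c\prod_j\ell_j^{k_j}$, where $k_j\ge1$ and $\sum_jk_j=k=d-2$. If $dg$ is the Haar probability measure, then

$$
\int_{\mathbb R^d}F\,dx=\int_Q\int_GF(gy)\,dg\;m(y)\,dy.\tag{2.1}
$$

In the two main examples these facts are elementary. For $SO(d-1)$ we have $N=1$ and $m=cr^{d-2}$. For $SO(a)\times SO(d-a)$ the sector is a quadrant and $m=c\,y_1^{a-1}y_2^{d-a-1}$. In general,

$$
b=\sum_j\frac{k_jn_j}{\ell_j},\qquad\nabla\cdot b=-\sum_j\frac{k_j}{\ell_j^2},\qquad b\cdot y=k.\tag{2.2}
$$

We need a substitute for the distance to $\partial Q$ that is adapted to $b$. In polar coordinates, $\log m$ is strictly concave in the angle and tends to $-\infty$ at the sides of $Q$. Hence $m$ has a unique maximum point $e$ among the unit vectors in $Q$. Label the lines so that $\ell_1$ and $\ell_N$ vanish on the sides of $Q$, and set

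$$
\delta(y)=\min\Big\{\frac{\ell_1(y)}{\ell_1(e)},\frac{\ell_N(y)}{\ell_N(e)}\Big\},\qquad\kappa=\max\Big\{\frac1{\ell_1(e)},\frac1{\ell_N(e)}\Big\}.
$$

In the axisymmetric case, $\delta=r$. In general, $\delta$ is concave, it is linear on each side of the ray through $e$, and

$$
1\le|\nabla\delta|\le\kappa,\qquad \ell_j\ge\operatorname{dist}(\cdot,\partial Q)\ge\frac\delta\kappa,\qquad b\cdot\nabla\delta\ge0.\tag{2.3}
$$

For the last inequality, note that $\delta$ and $m$ both increase in the radial direction, and both increase in the angular direction toward $e$.

### 2.2 The vorticity equation

Let $v$ be a smooth symmetric field. On $\Sigma$ it is tangent to $\Sigma$, and we set $\omega=\partial_1v_2-\partial_2v_1$ there. By (ii), $\omega$ is odd under each reflection, so it vanishes on the $N$ lines.

Let $A$ belong to the Lie algebra of $G$, and let $Dv$ be the Jacobian matrix of $v$ in $\mathbb R^d$. Equivariance gives $(Dv)Ax=Av$. Differentiating the identity $v\cdot Ax=0$ gives $(Dv)^TAx=Av$. Thus $\Omega=Dv-(Dv)^T$ annihilates the tangent space of the orbit. At a point $y\in Q$, the matrix $\Omega$ therefore vanishes on $\Sigma^\perp$, and on $\Sigma$ it is $\omega(y)$ times the rotation by a right angle. In particular, $|\Omega(gy)|=\sqrt2\,|\omega(y)|$.

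**Lemma 2.1.** *The heat semigroup, the Laplacian and the Leray projection map symmetric $H^\infty$ fields to symmetric fields.*

**Proof.** The symmetric fields form a closed subspace $\mathcal S$ of $L^2(\mathbb R^d)$. By (2.1), the fields $v(gy)=gv(y)$ generated by $v\in C_c^\infty(Q;\mathbb R^2)$ are dense in $\mathcal S$.

For such a field, $\sum_{i,j}A_{ij}\partial_jv_i=0$ for every $A$ in the Lie algebra. Indeed, at $y\in Q$ this sum equals $\pm\omega\,(Ae_1\cdot e_2)$, where $e_1,e_2$ is an orthonormal basis of $\Sigma$, and $Ae_1\perp\Sigma$ by (i). At the point $gy$ we apply the same argument to $g^{-1}Ag$.

It follows that $\hat v(\eta)\cdot A\eta=0$ for all $\eta$. As $\hat v$ is also equivariant, the Fourier transform preserves the complexification of $\mathcal S$, and so does its inverse. Multiplication by a function of $|\eta|$ preserves symmetry, and so does the map $\hat v\mapsto\eta(\eta\cdot\hat v)/|\eta|^2$. $\Box$

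If $u$ is symmetric, then so is $u\cdot\nabla u$, because $u$ is tangent to $\Sigma$ along $\Sigma$. The standard Picard iteration in $H^s$, with $s>d/2+1$, therefore stays in the symmetric class. Under the assumptions of Theorem 1.1, it yields a unique maximal solution $u\in C^\infty([0,T^*);H^\infty)$, which is symmetric. The product estimate $\|u\otimes u\|_{H^s}\le C\|u\|_{L^\infty}\|u\|_{H^s}$ (see [1, Chapter 2]) gives

$$
\frac d{dt}\|u\|_{H^s}^2\le C\|u\|_{L^\infty}^2\|u\|_{H^s}^2+2\|f\|_{H^s}\|u\|_{H^s}.
$$

Hence

$$
T^*<\infty\quad\Longrightarrow\quad\sup_{t<T^*}\|u(t)\|_\infty=\infty.\tag{2.4}
$$

We now derive (1.3). Testing $\operatorname{div}u=0$ against invariant functions and using (2.1) gives $\nabla\cdot(mu)=0$ in $Q$. Next, if $\varphi$ is the symmetric field generated by an element of $C_c^\infty(Q;\mathbb R^2)$, then

$$
\int_{\mathbb R^d}\Delta u\cdot\varphi\,dx=-\frac12\int_{\mathbb R^d}\Omega_u:\Omega_\varphi\,dx=-\int_Q\omega\,(\partial_1\varphi_2-\partial_2\varphi_1)\,m\,dy.
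$$

Since $\Delta u$ is symmetric, it equals $m^{-1}\nabla^\perp(m\omega)$ on $Q$, where $\nabla^\perp=(-\partial_2,\partial_1)$. For any planar field, $\operatorname{curl}(u\cdot\nabla u)=\nabla\cdot(u\omega)$. Restricting (1.1) to $Q$ and taking the planar curl, we obtain (1.3). By the trace theorem, functions in $H^\infty(\mathbb R^d)$ restrict to functions in $H^\infty(\Sigma)$.

### 2.3 A bound for the velocity

The Biot–Savart kernel on $Q$ is dominated by the planar one.

**Lemma 2.2.** *Let $v\in H^\infty(\mathbb R^d)$ be symmetric and divergence-free, with vorticity $\omega\in L^1(Q)$. Let $e^{\Delta}$ be the heat operator of $\mathbb R^d$ at time one. There is a constant $C_B$, depending only on $G$, such that*

$$
\|v\|_\infty\le C_B\|\omega\|_1^{1/3}\|\omega\|_4^{2/3},\qquad\|v-e^{\Delta}v\|_1\le C_B\|\omega\|_1.\tag{2.5}
$$

**Proof.** Fix $y,y'\in Q$, and let $\sigma(R)$ be the Haar measure of the set $\{g:|gy'-y|<R\}$. Suppose that $y''\in y'+Q$ and $|y''-y'|<R$. Then $m(y'')\ge m(y')$, and $|gy''-y|<2R$ for every $g$ in that set. Applying (2.1) to the indicator function of the ball $B_{2R}(y)\subset\mathbb R^d$, we get

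$$
|B_{2R}|\ge\frac{\pi R^2}{2N}\,m(y')\,\sigma(R).
$$

Thus $m(y')\sigma(R)\le CR^{d-2}$. By (ii), $\sigma(R)=0$ for $R\le|y-y'|$, and therefore

$$
m(y')\int_G\frac{dg}{|gy'-y|^{d-1}}=(d-1)\int_{|y-y'|}^\infty\frac{m(y')\sigma(R)}{R^d}\,dR\le\frac C{|y-y'|}.\tag{2.6}
$$

Let $K_s$ be the heat kernel of $\mathbb R^d$. As $v$ is divergence-free, $\Delta v=\operatorname{div}\Omega$, and so

$$
|v-e^{\tau\Delta}v|\le C\int_0^\tau|\nabla K_s|*|\Omega|\,ds,\qquad\int_0^\tau|\nabla K_s(x)|\,ds\le\frac{Ce^{-|x|^2/(8\tau)}}{|x|^{d-1}}.
$$

Combining this with (2.1), (2.6) and the inequality $|gy'-y|\ge|y-y'|$ gives

$$
|v(y)-e^{\tau\Delta}v(y)|\le C\int_Q\frac{e^{-|y-y'|^2/(8\tau)}}{|y-y'|}\,|\omega(y')|\,dy'.
$$

Taking $\tau=1$ and integrating in $y$ proves the second estimate in (2.5).

As $\tau\to\infty$, we have $e^{\tau\Delta}v\to0$ uniformly, since $v\in L^2(\mathbb R^d)$. Splitting the last integral at $|y-y'|=R$, we find

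$$
|v(y)|\le CR^{1/2}\|\omega\|_4+CR^{-1}\|\omega\|_1.
$$

Optimizing in $R$ proves the first estimate. $\Box$

## 3 The smoothing estimate

Throughout this section, $\omega$ is a regular solution of (1.3) on $[0,T]$, and $\Gamma$ satisfies (1.4). We write $U(t)=\|u(t)\|_\infty$, and all differential operators are planar. The equation reads

$$
\partial_t\omega+\nabla\cdot\big((u-b)\omega\big)-\Delta\omega=h.\tag{3.1}
$$

Incompressibility gives $\nabla\cdot u=-u\cdot b$. By (2.2), the rate of compression of the total drift is

$$
S:=-\nabla\cdot(u-b)=\sum_jk_j\Big(\frac{u\cdot n_j}{\ell_j}-\frac1{\ell_j^2}\Big).
$$

No derivative of $u$ appears here. Using $U/\ell-1/\ell^2\le U^2/4$ and (2.3), we get

$$
S\le\frac{kU^2}4,\qquad S\le\frac{k\kappa U}{\delta}.\tag{3.2}
$$

### 3.1 Absorption at the boundary

We begin with a weighted form of Kato's inequality. It compares $|\omega|$ with a one-dimensional problem.

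**Lemma 3.1.** *For $0\le t_0\le t_1\le T$ we have*

$$
\|\omega(t_1)\|_1\le\|\omega(t_0)\|_1+\int_{t_0}^{t_1}\|h\|_1\,dt.\tag{3.3}
$$

*More generally, let $\Phi(t,s)\ge0$ be nondecreasing and concave in $s\ge0$, with $\Phi,\Phi_t,\Phi_s,\Phi_{ss}$ bounded and continuous. Suppose that*

$$
\Phi_t+\kappa U\Phi_s+\Phi_{ss}\le-F
$$

*for a continuous function $F(t,s)\ge0$. Then, with $\Phi$ and $F$ evaluated at $s=\delta(y)$,*

$$
\int_Q|\omega|\Phi\,dy\Big|_{t_0}^{t_1}+\int_{t_0}^{t_1}\!\!\int_Q|\omega|F\,dy\,dt\le\int_{t_0}^{t_1}\!\!\int_Q|h|\Phi\,dy\,dt.\tag{3.4}
$$

**Proof.** Let $\beta(\omega)=\sqrt{\omega^2+\varepsilon^2}-\varepsilon$. This function is convex, $|\beta'|\le1$, and $0\le\omega\beta'-\beta\le\varepsilon$. By (3.1) and (3.2),

$$
\partial_t\beta+\nabla\cdot\big((u-b)\beta\big)-\Delta\beta=\beta'h-\beta''|\nabla\omega|^2+(\omega\beta'-\beta)S\le|h|+\frac{\varepsilon kU^2}4.\tag{3.5}
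$$

Put $\chi(y)=\exp(-\eta\sqrt{1+|y|^2})$ with $0<\eta<1$, and $\phi=\Phi(t,\delta(y))\chi(y)$. Since $b\cdot y=k$, we have $|b\cdot\nabla\chi|\le k\eta\chi$. Away from the ray through $e$, the properties (2.3) and the signs $\Phi_s\ge0\ge\Phi_{ss}$ give

$$
\partial_t\phi+(u-b)\cdot\nabla\phi+\Delta\phi\le(\Phi_t+\kappa U\Phi_s+\Phi_{ss})\chi+C'\eta\chi\le-F\chi+C'\eta\chi,
$$

with $C'$ independent of $\eta$. Since $\delta$ is concave and $\Phi_s\ge0$, the part of $\Delta\phi$ carried by that ray is a nonpositive measure.

Multiply (3.5) by $\phi$ and integrate by parts. Near $\partial Q$ we have $\beta=O(\delta^2)$, $\nabla\beta=O(\delta)$ and $b=O(1/\delta)$, so there are no boundary terms. Letting $\varepsilon\to0$, we obtain

$$
\int_Q|\omega|\phi\,dy\Big|_{t_0}^{t_1}+\int_{t_0}^{t_1}\!\!\int_Q|\omega|F\chi\le\int_{t_0}^{t_1}\!\!\int_Q|h|\phi+C'\eta\int_{t_0}^{t_1}\!\!\int_Q|\omega|\chi.
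$$

First take $\Phi=1$ and $F=0$, apply Gronwall's inequality, and let $\eta\to0$. This proves (3.3). In particular, $\|\omega(t)\|_1\le\Gamma$ on $[0,T]$. The last term above therefore tends to zero with $\eta$ for every admissible $\Phi$, and (3.4) follows. $\Box$

The next lemma limits the time that circulation can spend near the boundary. It allows the length scale to shrink at the parabolic rate and to grow arbitrarily fast.

**Lemma 3.2.** *Let $\lambda\in C^1[t_0,t_1]$ be positive, and suppose that for some $B\ge2$*

$$
\lambda\lambda'\ge-B,\qquad\kappa\lambda U\le B.
$$

*Then for every $\rho>0$,*

$$
\int_{t_0}^{t_1}\frac1{\lambda(t)^2}\int_{\{\delta<\rho\lambda(t)\}}|\omega|\,dy\,dt\le\Gamma e^{B(1+\rho)^2}.\tag{3.6}
$$

**Proof.** The function $\psi(\sigma)=e^{-B(1+\sigma)^2}$ is decreasing and convex on $[0,\infty)$. Set $\Phi(t,s)=1-\psi(\sigma)$, where $\sigma=s/\lambda(t)$. Then

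$$
\begin{aligned}
\lambda^2(\Phi_t+\kappa U\Phi_s+\Phi_{ss})&=(\kappa\lambda U-\lambda\lambda'\sigma)|\psi'|-\psi''\\
&\le B(1+\sigma)|\psi'|-\psi''=\big(2B-2B^2(1+\sigma)^2\big)\psi\le-\psi.
\end{aligned}
$$

Apply (3.4) with $F=\psi/\lambda^2$. Since $0\le\Phi\le1$, inequalities (3.3) and (1.4) give $\iint|\omega|F\le\Gamma$. Finally, $\psi\ge e^{-B(1+\rho)^2}$ when $\sigma<\rho$. $\Box$

### 3.2 The Nash estimate

We now assume the hypotheses of Lemma 1.3. The constants below depend only on $G$ and $C_0$.

**Lemma 3.3.** *There are constants $c_0,C_1,C>0$ such that*

$$
\lambda\lambda'\ge-C\Gamma^2\tag{3.7}
$$

*and*

$$
\frac d{dt}\log\lambda^{-6}\le-\frac{c_0}{\lambda^2}+C\Gamma^{5/2}\frac{\mu}{\lambda^2}+\frac C{L^2},\qquad\text{where }\ \mu(t)=\int_{\{\delta<C_1\Gamma\lambda(t)\}}|\omega|\,dy.\tag{3.8}
$$

**Proof.** Set

$$
Z=\int_Q\omega^4\,dy,\qquad D=\int_Q|\nabla(\omega^2)|^2\,dy,\qquad Y=Z+\Gamma^4L^{-6}=\Gamma^4\lambda^{-6}.
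$$

We multiply (3.1) by $4\omega^3$ and integrate by parts. This is legitimate because $\omega/\delta\in L^2\cap L^\infty(Q)$, by Hardy's inequality and the Lipschitz bound for $\omega$. The second condition in (1.6) says that $\|h\|_4\le Y^{1/4}L^{-2}$. Hence

$$
Y'=-3D+3\int_QS\omega^4\,dy+4\int_Q\omega^3h\,dy\le-3D+3\int_QS\omega^4\,dy+\frac{4Y}{L^2}.\tag{3.9}
$$

The flow enters only through $S$. By (3.2) and (1.6),

$$
3S\le C_2\Gamma^2\lambda^{-2}\quad\text{in }Q.\tag{3.10}
$$

Since $\lambda\le L$ and $\Gamma\ge1$, it follows that $Y'\le C\Gamma^2\lambda^{-2}Y$. As $Y'/Y=-6\lambda'/\lambda$, this is (3.7).

To prove (3.8), extend $\omega^2$ by zero outside $Q$. The planar inequalities of Nash and Ladyzhenskaya give

$$
Z\le CD^{1/2}\int_Q\omega^2\,dy,\qquad\int_Q\omega^8\,dy\le C_3ZD.\tag{3.11}
$$

By Hölder's inequality and (3.3), we have $\int_Q\omega^2\le\Gamma^{2/3}Z^{1/3}$. The first inequality in (3.11) then becomes $D\ge c(Z/\Gamma)^{4/3}$, and so

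$$
D\ge c\,\Gamma^4(\lambda^{-6}-L^{-6})^{4/3}\ge c\,\Gamma^4\big(2^{-1/3}\lambda^{-8}-L^{-8}\big)\ge Y\Big(\frac{c_0}{\lambda^2}-\frac C{L^2}\Big).\tag{3.12}
$$

Let $C_1=3k\kappa C_0/c_0$ and $E=\{\delta<C_1\Gamma\lambda\}$. Outside $E$, the second bound in (3.2) gives $3S\le c_0\lambda^{-2}$. Therefore

$$
3\int_{Q\setminus E}S\omega^4\,dy\le\frac{c_0Y}{\lambda^2}.\tag{3.13}
$$

Inside $E$ we use the inequality $\omega^4\le a^3|\omega|+a^{-4}\omega^8$, valid for every $a>0$. With (3.10) and (3.11), it gives

$$
3\int_ES\omega^4\,dy\le\frac{C_2\Gamma^2}{\lambda^2}\big(a^3\mu+C_3a^{-4}YD\big).
$$

Choose $a^4=C_2C_3\Gamma^2\lambda^{-2}Y$. Then $a^3=C\Gamma^{9/2}\lambda^{-6}=C\Gamma^{1/2}Y$, and

$$
3\int_ES\omega^4\,dy\le C\Gamma^{5/2}\frac{\mu Y}{\lambda^2}+D.\tag{3.14}
$$

Insert (3.13) and (3.14) into (3.9), and estimate the remaining term $-2D$ by (3.12). Dividing by $Y$ gives (3.8). $\Box$

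### 3.3 Proof of Lemma 1.3

By (3.7) and (1.6), Lemma 3.2 applies on $[0,T]$ with $B=C\Gamma^2$ and $\rho=C_1\Gamma$. It yields

$$
\int_0^T\frac{\mu}{\lambda^2}\,dt\le e^{C\Gamma^4}.\tag{3.15}
$$

Fix $t\in(0,T]$ and let $\tau=\min\{t,L^2\}$. For $t-\tau\le s\le t$, put $I(s)=\int_s^t\lambda^{-2}\,dt'$. Integrating (3.8) over $[s,t]$ and using (3.15), we find

$$
\log\frac{\lambda(t)^{-6}}{\lambda(s)^{-6}}\le-c_0I(s)+P,\qquad P=e^{C\Gamma^4},
$$

with a larger constant $C$. Equivalently,

$$
\lambda(t)^{-2}\le e^{P/3}\lambda(s)^{-2}e^{-c_0I(s)/3}=\frac{3e^{P/3}}{c_0}\,\frac d{ds}e^{-c_0I(s)/3}.
$$

Integration in $s$ over $[t-\tau,t]$ gives $\tau\lambda(t)^{-2}\le3e^{P/3}/c_0$. This proves (1.7). $\Box$

## 4 Global regularity and decay

### 4.1 Absence of blow-up

We prove Theorem 1.1. Suppose that $T^*<\infty$. The vorticity of an $H^\infty$ field need not belong to $L^1(Q)$, so we first subtract the linear evolution, in the spirit of [3].

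Let $w$ solve the time-dependent Stokes system with initial data $u_0$ and force $f$. By Lemma 2.1, $w$ is symmetric, and it is bounded in every $H^s(\mathbb R^d)$ on $[0,T^*]$. Its vorticity $\omega_w$ solves (1.3) with zero drift and source $\operatorname{curl}f$. Hence the vorticity $\zeta$ of $v=u-w$ solves (1.3) with drift $u$, zero initial data and source

$$
h=-\nabla\cdot(u\omega_w)=-u\cdot q,\qquad q=\nabla\omega_w-b\,\omega_w.
$$

Since $\omega_w$ vanishes on each line $\{\ell_j=0\}$, Hardy's inequality shows that $q$ is bounded in $L^2\cap L^\infty(Q)$ on $[0,T^*]$. In particular, $\|h\|_1\le\|u\|_2\|q\|_2$ is bounded on $[0,T]$ for each $T<T^*$. Thus $\zeta$ is a regular solution on each such interval.

**Step 1: the circulation stays bounded.** The energy inequality bounds $u$, and hence $v$, in $L^2(\mathbb R^d)$ on $[0,T^*)$. It follows that $w+e^\Delta v$ is bounded in every $H^s(\mathbb R^d)$, and so in $L^2(Q)$ by the trace theorem. Write $u=(v-e^\Delta v)+(w+e^\Delta v)$ and use (2.5):

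$$
\|h\|_1\le\|q\|_\infty\|v-e^\Delta v\|_1+\|q\|_2\|w+e^\Delta v\|_2\le C_*(1+\|\zeta\|_1).
$$

The constant $C_*$ does not depend on $t<T^*$. By (3.3) and Gronwall's inequality,

$$
\Gamma:=1+\int_0^{T^*}\|h\|_1\,dt<\infty,\qquad\|\zeta(t)\|_1\le\Gamma\quad\text{for }t<T^*.
$$

**Step 2: the velocity stays bounded.** Let $C_0=C_B+1$, and choose $L>0$ so small that on $[0,T^*]$

$$
L\|w\|_\infty\le1,\qquad C_0L^{5/2}\|q\|_4\le1.
$$

Define $\lambda$ by (1.5), with $\zeta$ in place of $\omega$. Then $\|\zeta\|_4\le\Gamma\lambda^{-3/2}$ and $\lambda\le L$. By (2.5),

$$
\|u\|_\infty\le\frac{C_B\Gamma}\lambda+\frac1L\le\frac{C_0\Gamma}\lambda,\qquad\|h\|_4\le\frac{C_0\Gamma}\lambda\|q\|_4\le\Gamma\lambda^{-3/2}L^{-2}.
$$

Thus Lemma 1.3 applies on $[0,T]$ for every $T<T^*$, with the same $\Gamma$, $L$ and $C_0$. It bounds $1/\lambda$, and therefore $\|u\|_\infty$, on $[T^*/2,T^*)$. This contradicts (2.4) and proves Theorem 1.1. $\Box$

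### 4.2 The scale-invariant bound and the long time limit

We prove Theorem 1.2. Now $\omega$ itself is a regular solution of (1.3), with $h=0$. By (3.3), the norm $\|\omega(t)\|_1$ is nonincreasing. By (2.5), the conditions (1.6) hold with $C_0=C_B+1$ for every $L$.

For a given $t>0$, apply Lemma 1.3 with $T=t$ and $L=\sqrt t$. Since $\|u\|_\infty\le C_0\Gamma/\lambda$ and $\|\omega\|_4\le\Gamma\lambda^{-3/2}$, we obtain

$$
t^{1/2}\|u(t)\|_\infty+t^{3/4}\|\omega(t)\|_4\le K:=\exp\exp(C\Gamma^4).\tag{4.1}
$$

It remains to show that the circulation tends to zero. Fix $\rho>0$. By (4.1), Lemma 3.2 applies on $[1,T]$ with $\lambda(t)=\sqrt t$ and $B=2+\kappa K$, and its bound does not depend on $T$. Since $\int_1^\infty dt/t=\infty$, we conclude that

$$
\liminf_{T\to\infty}\int_{\{\delta<\rho\sqrt T\}}|\omega(T)|\,dy=0.\tag{4.2}
$$

To control the rest of the sector, use Lemma 3.1 on $[1,T]$ with $F=0$ and

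$$
\Phi(t,s)=1-\exp\Big(-\frac{s+2\kappa K(\sqrt T-\sqrt t)}{\rho\sqrt T}\Big).
$$

This function is admissible, because $\Phi_t=-\kappa Kt^{-1/2}\Phi_s\le-\kappa U\Phi_s$ and $\Phi_{ss}\le0$. Moreover, $\Phi(T,s)\ge1/2$ for $s\ge\rho\sqrt T$. Therefore

$$
\frac12\int_{\{\delta\ge\rho\sqrt T\}}|\omega(T)|\,dy\le\int_Q|\omega(1)|\min\Big\{1,\frac{\delta}{\rho\sqrt T}\Big\}\,dy+\frac{2\kappa K\Gamma}\rho.
$$

The integral on the right tends to zero as $T\to\infty$, by dominated convergence. Together with (4.2) and the monotonicity of $\|\omega(t)\|_1$, this gives

$$
\lim_{t\to\infty}\|\omega(t)\|_1\le\frac{4\kappa K\Gamma}{\rho}.
$$

Since $\rho$ is arbitrary, the limit is zero. Finally, (2.5) and (4.1) give

$$
t^{1/2}\|u(t)\|_\infty\le C_BK^{2/3}\|\omega(t)\|_1^{1/3}\to0.
$$

This completes the proof of Theorem 1.2. $\Box$

## References

[1] H. Bahouri, J.-Y. Chemin and R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

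[2] H. Berestycki, A. Kiselev, A. Novikov and L. Ryzhik, The explosion problem in a flow, *J. Anal. Math.* 110 (2010).

[3] C. P. Calderón, Existence of weak solutions for the Navier–Stokes equations with initial data in $L^p$, *Trans. Amer. Math. Soc.* 318 (1990).

[4] E. Carlen and M. Loss, Optimal smoothing and decay estimates for viscously damped conservation laws, with applications to the 2-D Navier–Stokes equation, *Duke Math. J.* 81 (1995).

[5] K. Choi, I.-J. Jeong and D. Lim, Global regularity for some axisymmetric Euler flows in $\mathbb R^d$, preprint, 2022.

[6] P. Constantin, A. Kiselev, L. Ryzhik and A. Zlatoš, Diffusion and mixing in fluid flow, *Ann. of Math.* 168 (2008).

[7] T. Drivas and T. Elgindi, Singularity formation in the incompressible Euler equation in finite and infinite time, *EMS Surv. Math. Sci.* 10 (2023).

[8] H. Feng and V. Šverák, On the Cauchy problem for axi-symmetric vortex rings, *Arch. Ration. Mech. Anal.* 215 (2015).

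[9] Th. Gallay and V. Šverák, Remarks on the Cauchy problem for the axisymmetric Navier–Stokes equations, *Confluentes Math.* 7 (2015).

[10] W.-Y. Hsiang and H. B. Lawson, Minimal submanifolds of low cohomogeneity, *J. Differential Geom.* 5 (1971).

[11] T. Kato, Strong solutions of the Navier–Stokes equation in Morrey spaces, *Bol. Soc. Brasil. Mat.* 22 (1992).

[12] B. Khesin and C. Yang, Higher-dimensional Euler fluids and Hasimoto transform: counterexamples and generalizations, *Nonlinearity* 34 (2021).

[13] T. Kato, Schrödinger operators with singular potentials, *Israel J. Math.* 13 (1972). (The inequality adapted in Lemma 3.1.)

[14] O. A. Ladyzhenskaya, Unique global solvability of the three-dimensional Cauchy problem for the Navier–Stokes equations in the presence of axial symmetry, *Zap. Nauchn. Sem. LOMI* 7 (1968).

[15] B. Lai, R. Zhang and X. Zheng, Smooth forward self-similar solutions of the incompressible Navier–Stokes equations in high dimensions, arXiv:2611.22463.

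[16] Y. Y. Li and Z. Yang, Regular solutions of the stationary Navier–Stokes equations on high dimensional Euclidean space, arXiv:2101.03640.

[17] E. Miller and T.-P. Tsai, On the regularity of axisymmetric, swirl-free solutions of the Euler equation in four and higher dimensions, preprint, 2022.

[18] H. F. Münzner, Isoparametrische Hyperflächen in Sphären I, II, *Math. Ann.* 251 (1980) and 256 (1981).

[19] J. Nash, Continuity of solutions of parabolic and elliptic equations, *Amer. J. Math.* 80 (1958).

[20] R. Palais and C.-L. Terng, *Critical Point Theory and Submanifold Geometry*, Lecture Notes in Math. 1353, Springer, 1988.

[21] F. Shao, D. Wei and Z. Zhang, Global regularity of axisymmetric Euler equations without swirl in higher dimensions, *Acta Math. Sin. (Engl. Ser.)*.

[22] J. Shatah and M. Struwe, Regularity results for nonlinear wave equations, *Ann. of Math.* 138 (1993).

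[23] M. R. Ukhovskii and V. I. Yudovich, Axially symmetric flows of ideal and viscous fluids filling the whole space, *J. Appl. Math. Mech.* 32 (1968).

[24] W. Wang and G. Yang, Regular solutions of the stationary Navier–Stokes equations in arbitrarily high dimensions, arXiv:2609.24206.
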